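\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\tb}{\tilde b}
\newcommand{\mc}{\mathcal}
\newcommand{\rsc}{\rho_{\rm sc}}
\newcommand{\diff}{\,\mathrm{d}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tr}{Tr}

\title{Betti Numbers of Random Hypersurfaces Beyond Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine every expected Betti number of a Kostlan random hypersurface of degree $d\geq3$ in the sphere $S^n$, uniformly in the degree, up to a factor $e^{O(n)}$, and up to $e^{o(n)}$ near the middle dimension. In particular, the Nazarov--Sodin constant of this ensemble is $3^{-n^2/4+o(n^2)}$; the earlier lower bound was doubly exponentially small. We show that the hypersurface passes from connected to disconnected at degree $3^{n/2+o(n)}$, and we compute the exponential growth of the mean Betti numbers of sublevel sets of mixed spherical spin glasses.

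The proof extends the determinant concentration of Ben Arous, Bourgade and McKenna \cite{BBM} to matrices conditioned on their index, and uses it to count nearly degenerate critical points.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview.}
Let $P_d$ be the Kostlan polynomial of degree $d$ in $n+1$ real variables, that is, the centered Gaussian form with $\E[P_d(x)P_d(x')]=\langle x,x'\rangle^d$. This paper is about the Betti numbers of
\[
Z=Z_{n,d}=\{x\in S^n:P_d(x)=0\}
\]
when the dimension is large. For fixed $n$ and $d\to\infty$, each $\E[b_i(Z)]$ has order $d^{n/2}$. However, away from the middle dimension, the known bounds of Gayet and Welschinger on the constant are $e^{-cn^2}$ from above and $\exp(-2e^{70n})$ from below. We close this gap. If $W$ is an $n\times n$ matrix from the Gaussian Orthogonal Ensemble (GOE), then for every $d\geq3$ and $i\leq(n-1)/2$ the reduced Betti numbers satisfy
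\begin{equation}\label{eqn:informal}
\E[\tb_i(Z)]=(d-1)^{n/2}\;\P(W\text{ has at most $i$ negative eigenvalues})\;e^{O(n)}.
\end{equation}

Morse theory bounds Betti numbers from above by numbers of critical points. The difficulty is the reverse direction, because handles can cancel. Our lower bound has three steps.
\begin{enumerate}
\item[(1)] Two critical points of indices $i$ and $i+1$ that are about to merge, and whose values lie on opposite sides of the level, force a nonzero class in $H_i$. We call this configuration a \emph{fold}. It can be recognized from a few derivatives at one point.
\item[(2)] The Kac--Rice formula writes the mean number of folds as an expected absolute determinant, restricted to a rare event.
\item[(3)] The determinant is essentially constant at exponential scale, so the restriction costs no more than the probability of that event.
\end{enumerate}
Step (3) is the idea of \cite{BBM}: regularize the logarithm, use concentration of the spectral measure, and remove the regularization with a Wegner estimate. We exploit the fact that this concentration has speed $n^2$, so it survives conditioning on events of probability $e^{-o(n^2)}$, and survives in a weaker form at probability $e^{-O(n^2)}$. The usual Wegner estimate does not survive such conditioning, and we prove a substitute.

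After some history, the rest of this section states a general bound (Theorem \ref{thm:general}) and its consequences. Section \ref{sec:det} contains the determinant estimates, Section \ref{sec:general} proves the general bound, and Section \ref{sec:models} applies it to the models.

\subsection{History.}
Three lines of work are relevant.

First, one can fix the dimension and let the degree grow. Nazarov and Sodin introduced the barrier method for counting nodal components \cite{NS09}. They later proved that $b_0(Z)/(d^{n/2}|S^n|)$ converges to a constant $\nu_n>0$ \cite{NS16}, whose value is unknown for $n\geq2$. See also \cite{LL15}, and \cite{Wig21} for higher Betti numbers. The closest results to ours are those of Gayet and Welschinger, which hold on general real projective manifolds. In \cite{GW16} they bounded $\limsup_d d^{-n/2}\E[b_i]$ by an expected GOE determinant restricted to index $i$, and observed that this bound is very small away from the middle dimension. In \cite{GW14} they used barriers to obtain the lower bound $\exp(-2e^{70n})$, times the volume. Upper bounds on $b_0$ through local extrema appear in \cite{FLL15}, and Betti numbers at high levels, in fixed dimension, are found in \cite{Gay22}. We know of no earlier lower bound on $\nu_n$ of the form $\exp(-n^{O(1)})$.

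Second, the mean Euler characteristic can be computed exactly, for hypersurfaces \cite{Pod99,Bur07} and for sublevel sets of spin glasses \cite{AB13}. This gives a lower bound on the sum of the Betti numbers when it does not vanish, but not on any individual one.

Third, the critical points of high-dimensional random functions have been counted with random matrix theory \cite{Fyo04,ABC13,AB13}; see \cite{Sub26} for a survey and \cite{CLS26,KM26} for recent work on non-Gaussian disorder. These counts give upper bounds on homology. Our results identify situations where they are attained.

The fold itself is the classical birth--death singularity. Using it to force topology is a form of the barrier method, with two differences: the barrier is polynomially small, and its location is selected by the Kac--Rice formula.

\subsection*{Notations.}
Homology is taken over any fixed field. We write $b_i$ and $\tb_i$ for the Betti numbers and reduced Betti numbers, with $\tb_i(\emptyset)=0$. The matrix $W$ is real symmetric of size $n$, with density proportional to $e^{-n\Tr W^2/4}$, eigenvalues $\lambda_1\leq\dots\leq\lambda_n$ and empirical measure $\hat\mu_W$. The number of negative eigenvalues of a matrix is $\ind(\cdot)$, and
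\[
p_{n,i}=\P(\ind W\leq i)=\P(\lambda_{i+1}>0).
\]
The semicircle law on $[-2,2]$ is $\rsc$, and $\Omega(x)=\int\log|\lambda-x|\,\rsc(\mathrm d\lambda)$. Recall that $\Omega(x)\leq x^2/4-1/2$, with equality on $[-2,2]$. Wasserstein distances are $\mc W_1,\mc W_2$. Constants $c,C>0$ may change from line to line, and never depend on $n$, $d$ or $i$.

\subsection{General theorem for isotropic fields.}
Consider $f=\sum_{m\geq1}\gamma_mP_m$ on $S^n$, with independent Kostlan polynomials $P_m$. Its covariance is $\xi(\langle x,x'\rangle)$, where $\xi(t)=\sum_m\gamma_m^2t^m$. We normalize $\xi(1)=1$ and write $\xi',\xi'',\xi'''$ for the derivatives at $1$. We make one of two assumptions.
\begin{itemize}
\item[(P)] Pure case. $\xi(t)=t^d$, where $d\geq3$ may depend on $n$ in any way.
\item[(M)] Mixed case. $\xi$ is a fixed polynomial of degree at least $3$ that is not a monomial. Constants may depend on $\xi$.
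\end{itemize}
Let $(f_0,r)$ be a centered Gaussian pair, independent of $W$, with $\E f_0^2=1$, $\E f_0r=\xi'$ and $\E r^2=\xi'+\xi''$. Set
\begin{equation}\label{eqn:parameters}
s=\frac{r}{\sqrt{n\xi''}},\qquad \sigma=\frac{\sqrt{n\xi''}}{\xi'},\qquad \ell=n^{-25},\qquad
K_n=|S^n|\Big(\frac{n\xi''}{2\pi\xi'}\Big)^{n/2}\sim\sqrt2\Big(\frac{e\xi''}{\xi'}\Big)^{n/2}.
\end{equation}
In both cases $c\sqrt n\leq\sigma\leq C\sqrt n$. For a level $v\in\R$, let $\mc E_i(v)$ be the event that
\[
f_0-v\in\Big(-\frac{2\ell^3}3,-\frac{\ell^3}3\Big),\qquad \sigma(\lambda_{i+1}-s)\in(6\ell,8\ell),\qquad \min_{j\neq i+1}|\lambda_j-s|>n^{-5},
\]
and that $|f_0|<n$, $|s|<3$ and $\Tr W^2<n^2$.

\begin{thm}\label{thm:general}
\textbf{(Betti numbers and restricted determinants)} Assume (P) or (M), and write $D=|\det(W-s)|$. For $n\geq n_0$, all $v\in\R$ and all $0\leq i\leq n-1$,
\[
cn^{-5}\,\E[D\1_{\mc E_i(v)}]\leq\frac{\E[\tb_i(\{f\leq v\})]}{K_n}\leq\min\Big\{\E[D\1_{f_0<v,\ \ind(W-s)=i}],\ \E[D\1_{f_0>v,\ \ind(W-s)=i+1}]\Big\}.
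\]
\end{thm}

\noindent\emph{Comments on the result.} (i) The upper bound is standard Morse theory, applied from both sides of the level. The lower bound is the new part. (ii) Terms of degree at least $3$ are needed for folds to exist. (iii) We have not optimized the powers of $n$.

\subsection{Kostlan hypersurfaces.}
By Poincar\'e duality it is enough to consider $i\leq(n-1)/2$.

\begin{thm}\label{thm:kostlan}
\textbf{(Mean Betti numbers in all degrees)} There are absolute constants $C,n_0$ such that, for $n\geq n_0$, $d\geq3$ and $0\leq i\leq(n-1)/2$,
\begin{equation}\label{eqn:kostlan}
\Big|\log\E[\tb_i(Z_{n,d})]-\frac n2\log(d-1)-\log p_{n,i}\Big|\leq Cn.
\end{equation}
If $i/n\to1/2$, the left-hand side is $o(n)$, uniformly in $d$. Moreover $\E[\sum_jb_j(Z_{n,d})]=(d-1)^{n/2}e^{o(n)}$, uniformly in $d$.
\end{thm}

The probabilities $p_{n,i}$ are well studied. When $i/n\to\alpha<1/2$ they decay at speed $n^2$ \cite{BG97}, with a rate computed in \cite{MNSV11}. For $i=0$,
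\begin{equation}\label{eqn:DM}
\lim_{n\to\infty}n^{-2}\log p_{n,0}=-\frac{\log3}4;
\end{equation}
see \cite{DM08}, and \cite{BoG13} for rigorous expansions. Since $\log|S^n|=-\frac n2\log n+O(n)$, letting $d\to\infty$ in \eqref{eqn:kostlan} gives the following.

\begin{cor}\label{cor:NS}
\textbf{(Nazarov--Sodin and Gayet--Welschinger constants)} For $i\leq(n-1)/2$, the lower and upper limits as $d\to\infty$ of $\E[b_i(Z_{n,d})]/(d^{n/2}|S^n|)$ are both $p_{n,i}\,n^{n/2}e^{O(n)}$. In particular,
\[
\lim_{n\to\infty}\frac1{n^2}\log\nu_n=-\frac{\log3}4.
\]
\end{cor}

The next result concerns typical hypersurfaces. It is an analogue of the homological connectivity threshold for random complexes \cite{LM06}. Put $d_{n,i}=p_{n,i}^{-2/n}$.

\begin{thm}\label{thm:threshold}
\textbf{(Threshold for homology)} There is an absolute constant $C$ such that the following holds as $n\to\infty$, for any $d=d(n)\geq3$ and $i=i(n)\leq(n-1)/2$.
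\begin{itemize}
\item[(a)] If $d\leq d_{n,i}/C$, then $\P(\tb_i(Z)=0)\to1$.
\item[(b)] If $d\geq n^Cd_{n,i}$, then $\P\big(\tb_i(Z)\geq(d/(n^Cd_{n,i}))^{n/2}\big)\to1$.
\end{itemize}
In particular, fix $\epsilon>0$. With probability tending to one, $Z$ is nonempty and connected if $d\leq3^{(1/2-\epsilon)n}$, and has at least $3^{\epsilon n^2/4}$ components if $d\geq3^{(1/2+\epsilon)n}$.
\end{thm}

\noindent\emph{Comments on the results.} (i) Let $Z'\subset\R P^n$ be the projective hypersurface. With coefficients mod $2$, the Gysin sequence of the double cover gives $\frac12b_i(Z)\leq b_i(Z')\leq\sum_{j\leq i}b_j(Z)$. Thus Corollary \ref{cor:NS} and the connectivity threshold also hold for $Z'$. (ii) We do not identify the term of order $n$ in \eqref{eqn:kostlan} when $i/n\to\alpha<1/2$. (iii) For $d$ smaller than a power of $n$, our lower bounds are in expectation only.

\subsection{Mixed spherical spin glasses.}
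Under (M), the function $\sqrt n f$ is the Hamiltonian of a mixed spherical spin glass. Let $\kappa^2=\xi'+\xi''-(\xi')^2$, which is positive because $\xi$ is not a monomial. For $\alpha\in(0,1)$ define $y_\alpha$ by $\rsc((-\infty,y_\alpha])=\alpha$, and set
\[
Q(u,y)=\frac{u^2}2+\frac{(\sqrt{\xi''}\,y-\xi'u)^2}{2\kappa^2},\qquad
\Sigma(u,\alpha)=\frac12\log\frac{\xi''}{\xi'}+\frac{y_\alpha^2}4-Q(u,y_\alpha).
\]
This is the annealed complexity of critical points of energy $u$ and index $\alpha n$, found in \cite{AB13}.

\begin{thm}\label{thm:spin}
\textbf{(Homology of sublevel sets)} Assume (M). If $u\in\R$ and $i/n\to\alpha\in(0,1)$, then
\[
\lim_{n\to\infty}\frac1n\log\E\big[b_i(\{f\leq u\sqrt n\})\big]=\Sigma(u,\alpha).
\]
\end{thm}

Thus the homology at energy $u$ is governed by the critical points at that same energy. Once $u$ exceeds the maximizer of $\Sigma(\cdot,\alpha)$, the mean number of index-$i$ critical points below the level is exponentially larger than the mean of $b_i$.

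\section{Proofs of restricted determinant estimates}\label{sec:det}

\subsection{Definitions and common estimates.}
Fix $\delta\in(0,10]$ and put
\[
\eta=\delta^{2/3},\qquad\log_\eta(x)=\tfrac12\log(x^2+\eta^2),\qquad\mc R=\{\mc W_2(\hat\mu_W,\rsc)\leq\delta\}.
\]
The statements of this section hold for $n\geq n_0(\delta)$, with constants $c,C$ independent of $\delta$. The choice $\delta=10$ will give the errors $O(n)$, and $\delta\downarrow0$ the errors $o(n)$. The first lemma is the upper-bound scheme of \cite{BBM}, with the concentration argument of \cite{GZ00}.

\begin{lem}\label{lem:common}
(i) $\P(\mc R^c)\leq e^{-\delta^2n^2/5}$.

(ii) If $\mc W_1(\nu,\rsc)\leq2\delta$, then $\sup_{x\in\R}|\int\log_\eta(\lambda-x)\,\nu(\mathrm d\lambda)-\Omega(x)|\leq C\delta^{1/3}$.

(iii) For every event $\mc A$,
\[
\E[|\det(W-s)|\1_{\mc A}]\leq e^{C\delta^{1/3}n}\,\E[e^{n\Omega(s)}\1_{\mc A\cap\mc R}]+C^ne^{-\delta^2n^2/10}.
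\]
\end{lem}

\begin{proof}
By the Hoffman--Wielandt inequality, $\mc W_2(\hat\mu_W,\rsc)$ is $n^{-1/2}$-Lipschitz in the Frobenius norm. It therefore exceeds its mean by $t$ with probability at most $e^{-n^2t^2/4}$. The mean tends to zero by Wigner's theorem, which proves (i).

The function $\log_\eta$ is $\frac1{2\eta}$-Lipschitz, and
\begin{equation}\label{eqn:pieta}
\log_\eta(x)\geq\log|x|,\qquad\int_\R(\log_\eta(x)-\log|x|)\diff x=\pi\eta.
\end{equation}
Since $\rsc$ has density at most $1/\pi$, the difference in (ii) is at most $\delta/\eta+\eta\leq C\delta^{1/3}$.

For (iii), use (ii) on $\mc R$. On $\mc R^c$ use Cauchy--Schwarz, (i), and $\E[(\|W\|+|s|)^{2n}]\leq C^n$, which holds because $\E s^2\leq C/n$.
\end{proof}

\subsection{Lower bound under conditioning.}
When $W$ is forced to have an atypical index, its eigenvalues pile up near zero. The next lemma limits this effect. Its proof uses the Dyson--Schwinger identity, familiar from \cite{Joh98}.

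\begin{lem}\label{lem:wegner}
Let $1\leq k\leq n$ and $N(t)=\#\{j\neq k:|\lambda_j-\lambda_k|<t\}$. For all $|x|\leq3$ and $t>0$,
\[
\E[N(t)^2\mid\lambda_k=x]\leq Cn^2t.
\]
\end{lem}

\begin{proof}
Given $\lambda_k=x$, the variables $y_j=\lambda_j-x$, $j\neq k$, have density proportional to
\[
\prod_j|y_j|\prod_{j<l}|y_j-y_l|\,e^{-\frac n4\sum_j(x+y_j)^2}
\]
on the chamber $y_1<\dots<y_{k-1}<0<y_{k+1}<\dots<y_n$. This density vanishes on the boundary. For Lipschitz $\phi$ with $\phi(0)=0$, integration by parts gives
\[
\E\Big[\sum_j\phi'(y_j)+\sum_j\frac{\phi(y_j)}{y_j}+\sum_{j<l}\frac{\phi(y_j)-\phi(y_l)}{y_j-y_l}\Big]=\frac n2\,\E\Big[\sum_j(x+y_j)\phi(y_j)\Big].
\]
For $\phi(y)=y$ the left side is at most $n^2$. Hence $\E\sum_jy_j^2\leq Cn$, and $\E\sum_j|x+y_j|\leq Cn$.

Now take $\phi(y)=\max(-t,\min(y,t))$. Every term on the left is nonnegative, and the terms involving only points of $(-t,t)$ sum to at least $N(t)^2/2$. The right side is at most $Cn^2t$.
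\end{proof}

\begin{prop}\label{prop:lower}
Let $I\subset[-3,3]$ be an interval with $\P(\lambda_k\in I)\geq e^{-\delta^2n^2/10}$. There is an event $\mc B\subset\{\lambda_k\in I\}$, depending only on $W$, with $\P(\mc B)\geq\frac12\P(\lambda_k\in I)$, on which $\Tr W^2<n^2$ and, for every $x$ with $|x-\lambda_k|\leq n^{-7}$,
\[
\min_{j\neq k}|\lambda_j-x|>n^{-5},\qquad|\det(W-x)|\geq|x-\lambda_k|\,e^{n\Omega(\lambda_k)-C\delta^{1/3}n}.
\]
\end{prop}

\begin{proof}
Condition on $\lambda_k\in I$. The error made by regularizing the logarithm is
\[
\Delta=\sum_{j\neq k}\big(\log_\eta(\lambda_j-\lambda_k)-\log|\lambda_j-\lambda_k|\big)=\int_0^\infty N(t)\frac{\eta^2}{t(t^2+\eta^2)}\diff t.
\]
By Lemma \ref{lem:wegner}, $N(t)$ has conditional mean at most $Cn\sqrt t$. Thus $\Delta\geq0$ has conditional mean at most $C_0n\sqrt\eta=C_0\delta^{1/3}n$. Let
\[
\mc B=\{\lambda_k\in I\}\cap\mc R\cap\{N(2n^{-5})=0\}\cap\{\Delta\leq10C_0\delta^{1/3}n\}.
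\]
The last three events fail with conditional probabilities at most $e^{-\delta^2n^2/10}$, $Cn^{-3}$ and $1/10$, respectively. This gives the bound on $\P(\mc B)$.

On $\mc B$ we have $\Tr W^2\leq(1+\delta)^2n$, and Lemma \ref{lem:common}(ii) gives
\[
\sum_{j\neq k}\log|\lambda_j-\lambda_k|=\sum_{j=1}^n\log_\eta(\lambda_j-\lambda_k)-\log\eta-\Delta\geq n\Omega(\lambda_k)-C\delta^{1/3}n.
\]
Finally, $|\lambda_j-x|\geq(1-n^{-2})|\lambda_j-\lambda_k|$ for $j\neq k$.
\end{proof}

\subsection{Probabilities of the index.}

\begin{lem}\label{lem:index}
Let $0\leq i\leq(n-1)/2$.
\begin{itemize}
\item[(i)] We have $p_{n,i}\geq e^{-5n^2}$. If $i/n\to1/2$, then $p_{n,i}\geq e^{-o(n^2)}$.
\item[(ii)] For $0<a<b\leq n^{-2}$, we have $\P(a<\lambda_{i+1}<b)\geq c(b-a)p_{n,i}$.
\item[(iii)] $\P(\{\ind W\leq i+1\}\cap\mc R)\leq e^{C\delta^{1/3}n}p_{n,i}$.
\end{itemize}
\end{lem}

\begin{proof}
(i) If a set of matrices satisfies $A=-A$, a Gaussian change of variables and Jensen's inequality give $\P(W-t\in A)\geq e^{-t^2n^2/4}\P(W\in A)$. With $A=\{\|W\|<3\}$ and $t=4$ this yields
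\begin{equation}\label{eqn:shift}
\P(\lambda_1>1)\geq e^{-5n^2},
\end{equation}
and the first claim follows. For the second, take $A=\{\lambda_{i+1}>-t,\ \lambda_{n-i}<t\}$ with $t>0$ small and fixed. Its probability tends to one by the semicircle law.

(ii) The ordered eigenvalues have a log-concave joint density. By Pr\'ekopa's theorem \cite{Pre73}, $G(x)=\P(\lambda_{i+1}>x)$ is log-concave. We have $G(-3)\geq3/4$, and $G(0)\leq1/2$ by the symmetry $W\to-W$. So $\log G$ has slope at most $-c$ on $[0,\infty)$, and $G(a)-G(b)\geq c(b-a)G(a)$. By concavity and \eqref{eqn:shift},
\[
\log G(a)\geq(1-a)\log G(0)+a\log G(1)\geq\log p_{n,i}-5.
\]

(iii) List the eigenvalues in uniformly random order as $(x,y)\in\R\times\R^{n-1}$. Given $y$, the density of $x$ is proportional to $w_y(x)=e^{-nx^2/4}\prod_j|x-y_j|$. Call $y$ regular if its empirical measure is within $2\delta$ of $\rsc$ in $\mc W_1$. On $\mc R$ all eigenvalues are $O(\sqrt n)$, so deleting one changes $\hat\mu_W$ by $O(n^{-1/2})$ in $\mc W_1$, and $y$ is regular.

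For regular $y$, Lemma \ref{lem:common}(ii) and $\Omega(x)\leq x^2/4-1/2$ give
\[
w_y(x)\leq e^{-x^2/4}e^{-n/2+C\delta^{1/3}n}\qquad(x\in\R).
\]
Jensen's inequality, \eqref{eqn:pieta}, and $\Omega(x)=x^2/4-1/2$ on $[0,1]$ give
\[
\log\int_0^1w_y\geq\int_0^1\log w_y\geq-\frac n2-C\delta^{1/3}n.
\]
Hence $\int_{-\infty}^0w_y\leq e^{C\delta^{1/3}n}\int_0^\infty w_y$. Integrating over regular $y$ with exactly $i$ negative coordinates, we obtain
\[
\frac{i+1}n\,\P(\{\ind W=i+1\}\cap\mc R)\leq e^{C\delta^{1/3}n}\,\P(\ind W=i),
\]
which implies (iii).
\end{proof}

\section{Proof of the general theorem}\label{sec:general}

\subsection{Definitions and common estimates.}
Fix $x\in S^n$ and identify $x^\perp$ isometrically with $\R^n$. The \emph{chart at $x$} is $y\mapsto\sqrt{1-|y|^2/\xi'}\,x+y/\sqrt{\xi'}$, and we write $F(y)$ for $f$ in this chart. Expanding $\langle\cdot,\cdot\rangle^m$ by the binomial theorem shows that
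\begin{equation}\label{eqn:chart}
F(y)=\sum_m\gamma_m\sum_{k=0}^m\Big(1-\frac{|y|^2}{\xi'}\Big)^{(m-k)/2}h_{m,k}(y),
\end{equation}
where the $h_{m,k}$ are independent centered Gaussian forms of degree $k$ with covariance $\binom mk(\langle y,y'\rangle/\xi')^k$. Write the Taylor expansion at $0$ as
\[
F(y)=f_0+\langle g,y\rangle+\tfrac12\langle y,Hy\rangle+T(y)+O(|y|^4),
\]
with $T$ a cubic form. From \eqref{eqn:chart} we read off that $g$ is a standard Gaussian vector, that
\[
f_0=\sum_m\gamma_mh_{m,0},\qquad H=\sigma(W-s)\quad\text{with}\quad r=\sum_mm\gamma_mh_{m,0},
\]
and that
\begin{equation}\label{eqn:T}
T(y)=\sum_m\gamma_mh_{m,3}(y)-\frac{|y|^2}{2\xi'}\sum_m(m-1)\gamma_mh_{m,1}(y).
\end{equation}
Here $W$ is the GOE matrix defined by $\frac\sigma2\langle y,Wy\rangle=\sum_m\gamma_mh_{m,2}(y)$. The three objects $(f_0,r)$, $W$ and $(g,T)$ are independent, and $(f_0,r)$ has the law given in the introduction. Up to second order this is the computation of \cite{ABC13,AB13}.

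Almost surely $f$ is a Morse function and a given $v$ is a regular value. Let $\mc P$ be a property of $F$ on a ball around $0$ that is invariant under $O(n)$ and open in the $C^4$ topology. The weighted Kac--Rice formula \cite[Theorem 6.4]{AW09}, with monotone convergence, gives
\begin{equation}\label{eqn:KR}
\E\,\#\{x:\nabla f(x)=0,\ \mc P\text{ holds at }x\}=K_n\,\E\big[|\det(W-s)|\1_{\mc P}\,\big|\,g=0\big].
\end{equation}
The constant $K_n$ is the product of the rescaled volume $(\xi')^{n/2}|S^n|$, the density $(2\pi)^{-n/2}$ of $g$ at zero, and $\sigma^n$.

Put $M=n^5$, so that $\ell=M^{-5}$. We call $x$ an \emph{$(i,v)$-fold} if the following hold in the chart at $x$.
\begin{itemize}
\item[(F1)] $f_0-v\in(-2\ell^3/3,-\ell^3/3)$ and $|g|<\ell^3$.
\item[(F2)] $H$ has $i$ eigenvalues below $-1/M$, has $n-1-i$ eigenvalues above $1/M$, and has one eigenvalue in $(6\ell,8\ell)$, with unit eigenvector $e$.
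\item[(F3)] $|T(e)|\in(1,2)$.
\item[(F4)] $\|D^3F(y)\|<M$ and $\|D^4F(y)\|<M$ for $|y|\leq\frac12n^{-1/2}$.
\end{itemize}

\begin{lem}\label{lem:jets}
On $\mc E_i(v)\cap\{|g|<\ell^3\}$, properties (F1) and (F2) hold. On the same event, conditionally on $J=(f_0,r,g,W)$, property (F3) has probability at least $c$, and (F4) fails with probability at most $e^{-cn^4}$.
\end{lem}

\begin{proof}
The first claim follows from the definitions, since $\sigma\geq1$. The vector $e$ is a function of $W$. By \eqref{eqn:T}, $T(e)$ is conditionally Gaussian, with mean $O(|g|)$ and variance between $\xi'''/(6(\xi')^3)\geq c$ and $C$. This handles (F3).

For (F4), replace $|y|^2$ by $\sum_jy_j^2$ in \eqref{eqn:chart}, which extends $F$ holomorphically to $U=\{y\in\C^n:|y|\leq n^{-1/2}\}$. Since $m/\xi'\leq C$ whenever $\gamma_m\neq0$, the prefactors in \eqref{eqn:chart} are bounded by $C$ on $U$. There are at most $n^k$ monomials of degree $k$, so Cauchy--Schwarz gives
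\[
\E\sup_U|h_{m,k}|^2\leq\binom mk(\xi')^{-k}\leq\frac{C^k}{k!}.
\]
Therefore $\E\sup_U|F|^2\leq C$, uniformly in $d$ in case (P).

Write $F=\E[F\mid J]+\tilde F$, with $\tilde F$ independent of $J$. By Jensen's inequality $\E\sup_U|\tilde F|^2\leq C$, so Gaussian concentration gives $\P(\sup_U|\tilde F|>n^2/2)\leq e^{-cn^4}$. Next, express $J$ linearly through a standard Gaussian vector $\zeta$ that generates the same linear space. On our event $|\zeta|^2\leq Cn^3$, the main term being $\frac n2\Tr W^2$. Bessel's inequality then gives $|\E[F(y)\mid J]|\leq C|\zeta|\leq n^2/2$ on $U$. Finally, if $\sup_U|F|\leq n^2$, Cauchy's estimates bound the derivatives in (F4) by $Cn^4<M$.
\end{proof}

\subsection{Upper bound.}
Let $A=\{f\leq v\}$, which we may assume is nonempty. By Morse theory \cite{Mil63}, $b_i(A)$ is at most the number of critical points of index $i$ below $v$. Likewise, $\dim H_{i+1}(S^n,A)$ is at most the number of critical points of index $i+1$ above $v$. For $i\leq n-1$ the sequence
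\[
H_{i+1}(S^n,A)\to\tilde H_i(A)\to\tilde H_i(S^n)=0
\]
is exact, so the second count also bounds $\tb_i(A)$. Applying \eqref{eqn:KR} to both counts proves the upper bound of Theorem \ref{thm:general}. \qed

\subsection{Lower bound.}
We need two deterministic lemmas, whose proofs come after that of the bound. Write $B(x,\rho)$ for the image of $\{|y|\leq\rho\}$ under the chart at $x$. At the scales below, the charts are $2$-bi-Lipschitz for the spherical metric multiplied by $\sqrt{\xi'}$.

\begin{lem}\label{lem:link}
If $x_1,\dots,x_L$ are $(i,v)$-folds and the balls $B(x_j,6\ell)$ are disjoint, then $\tb_i(\{f\leq v\})\geq L$.
\end{lem}

\begin{lem}\label{lem:multiplicity}
Call a fold \emph{critical} if $g=0$ there. If $x$ is a critical $(i,v)$-fold, then $B(x,30\ell)$ contains at most $CM$ critical $(i,v)$-folds.
\end{lem}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:general}]
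Let $X$ be the number of critical $(i,v)$-folds. Select one, discard all those in its ball of radius $30\ell$, and repeat. By Lemma \ref{lem:multiplicity} this selects at least $X/(CM)$ folds, and their balls of radius $6\ell$ are disjoint. Lemma \ref{lem:link} gives $\tb_i(\{f\leq v\})\geq X/(CM)$. By \eqref{eqn:KR} and Lemma \ref{lem:jets},
\[
\E X\geq(c-e^{-cn^4})K_n\,\E[|\det(W-s)|\1_{\mc E_i(v)}].\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:link}]
We first construct, near one fold, two linked spheres on opposite sides of the level. Choose the sign of $e$ so that $\tau=T(e)\in(1,2)$, and write the small eigenvalue as $2q\ell$ with $q\in(3,4)$. Let $E_-$ and $E_+$ be spanned by the remaining eigenvectors with negative and positive eigenvalues. Their dimensions are $i$ and $n-1-i$. Put $w=\ell^{5/4}$.

For $|t|\leq5$ and $z\in E_-\cup E_+$ with $|z|\leq w$, Taylor's formula, (F1) and (F4) give
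\begin{equation}\label{eqn:normalform}
F(t\ell e+z)-v=\ell^3\psi(t)+\tfrac12\langle z,Hz\rangle+O(\ell^4+M\ell^2w+M\ell^4),
\end{equation}
where $\psi(t)=\ell^{-3}(f_0-v)+qt^2+\tau t^3$. The error is $O(M^{-1/4}\ell^3)=o(\ell^3)$. We have $|\psi|\leq351$ on $[-5,5]$, and
\begin{equation}\label{eqn:signs}
\psi(-5)<-25,\qquad\psi(-1)>\tfrac13,\qquad\psi(0)<-\tfrac13,\qquad\psi(1)>3.
\end{equation}
Consider the discs
\[
D_-=\{t\ell e+z:-5\leq t\leq0,\ z\in E_-,\ |z|\leq w\},\qquad
D_+=\{t\ell e+z:-1\leq t\leq1,\ z\in E_+,\ |z|\leq w\}.
\]
They have dimensions $i+1$ and $n-i$, and lie in $\{|y|\leq6\ell\}$.

We claim that $F<v$ on $\partial D_-$ and $F>v$ on $\partial D_+$. On the two end faces of each disc this follows from \eqref{eqn:normalform} and \eqref{eqn:signs}, because $\langle z,Hz\rangle$ has the favorable sign. On the lateral face $|z|=w$ we have $|\langle z,Hz\rangle|\geq w^2/M=M^{3/2}\ell^3$, which dominates all other terms.

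The sphere $\partial D_+$ meets $D_-$ only at $-\ell e$. This is an interior point of $D_-$, and the intersection is transversal. So the $i$-sphere $\partial D_-$ and the $(n-1-i)$-sphere $\partial D_+$ have linking number $\pm1$.

Now carry out this construction at every $x_j$, and regard the discs $D_\pm^j$ as subsets of $S^n$. Since $\{f\leq v\}$ avoids $\partial D_+^j$, inclusion induces a linear map
\[
\tilde H_i(\{f\leq v\})\longrightarrow\tilde H_i(S^n\setminus\partial D_+^j).
\]
By Alexander duality the target is one-dimensional, and is identified with the coefficient field by the linking number. The class of $\partial D_-^j$ is sent to $\pm1$. For $k\neq j$ the class of $\partial D_-^k$ is sent to $0$, since $D_-^k$ is disjoint from $\partial D_+^j$. Hence the $L$ classes $[\partial D_-^j]$ are linearly independent.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:multiplicity}]
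Let $y\neq0$ be a critical point of $F$ with $|y|\leq30\ell$. Since $g=0$, (F4) gives $|Hy|\leq M|y|^2/2$. This has two consequences.

First, all eigenvalues of $H$ exceed $6\ell$ in modulus, so $|y|\geq12\ell/M$. Applying this at each critical fold shows that distinct critical folds in $B(x,30\ell)$ are at least $c\ell/M$ apart in the chart at $x$.

Second, the component of $y$ orthogonal to $e$ has norm at most $M^2|y|^2/2\leq450M^2\ell^2=o(\ell/M)$. So the projections of these folds on the line $\R e$ are still $c\ell/M$-separated. They lie in a segment of length $60\ell$, which proves the lemma.
\end{proof}

\section{Applications to the models}\label{sec:models}

\subsection{Mean Betti numbers of Kostlan hypersurfaces.}
We prove Theorem \ref{thm:kostlan}. In case (P),
\[
s=f_0\sqrt{\frac d{(d-1)n}},\qquad K_n\sim\sqrt2\,e^{n/2}(d-1)^{n/2}.
\]
For $i\leq n-2$, the Mayer--Vietoris sequence of $S^n=\{f\leq0\}\cup\{f\geq0\}$ gives
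\begin{equation}\label{eqn:MV}
\tb_i(Z)=\tb_i(\{f\leq0\})+\tb_i(\{f\geq0\}).
\end{equation}
(If $Z$ is empty, all three terms vanish.) Thus $\E[\tb_i(Z)]=2\E[\tb_i(\{f\leq0\})]$.

Call $\delta\in(0,10]$ admissible if $p_{n,i}\geq e^{-\delta^2n^2/20}$. By Lemma \ref{lem:index}(i), $\delta=10$ is always admissible, and if $i/n\to1/2$ then every fixed $\delta$ is admissible for large $n$. So the first two claims of the theorem follow once we bound the left side of \eqref{eqn:kostlan} by $C\delta^{1/3}n$, for admissible $\delta$ and $n\geq n_0(\delta)$.

\medskip
\noindent\emph{Upper bound.} We use the second upper bound in Theorem \ref{thm:general}. If $f_0>0$ then $s>0$, so $\ind(W-s)=i+1$ implies $\ind W\leq i+1$. Since $d\geq3$,
\begin{equation}\label{eqn:savg}
\E[e^{n\Omega(s)}]\leq e^{-n/2}\,\E[e^{3f_0^2/8}]=2e^{-n/2}.
\end{equation}
Lemma \ref{lem:common}(iii), the independence of $s$ and $W$, and Lemma \ref{lem:index}(iii) now give
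\[
\E[\tb_i(Z)]\leq2K_n\Big(e^{-n/2+C\delta^{1/3}n}p_{n,i}+C^ne^{-\delta^2n^2/10}\Big).
\]
By admissibility the second term is negligible compared with the first.

\medskip
\noindent\emph{Lower bound.} Let $I=(\frac{13\ell}{2\sigma},\frac{15\ell}{2\sigma})$. By Lemma \ref{lem:index}(ii),
\[
\P(\lambda_{i+1}\in I)\geq n^{-C}p_{n,i}\geq e^{-\delta^2n^2/10}.
\]
Let $\mc B$ be the event of Proposition \ref{prop:lower} with $k=i+1$. Intersect it with the independent event $\{-2\ell^3/3<f_0<-\ell^3/3\}$, which has probability at least $c\ell^3$. On the intersection $\sigma|s|<\ell/2$. Hence $\mc E_i(0)$ holds there, and $|\det(W-s)|\geq n^{-C}e^{-n/2-C\delta^{1/3}n}$. This shows that
\begin{equation}\label{eqn:probE}
\P(\mc E_i(0))\geq n^{-C}p_{n,i},\qquad\E[|\det(W-s)|\1_{\mc E_i(0)}]\geq n^{-C}e^{-n/2-C\delta^{1/3}n}p_{n,i}.
\end{equation}
The lower bound in Theorem \ref{thm:general} finishes the proof of the first two claims.

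\medskip
\noindent\emph{Total Betti number.} Take $i=\lfloor(n-1)/2\rfloor$. By symmetry $\P(\ind W\leq i+1)\geq1/2$, so Lemmas \ref{lem:common}(i) and \ref{lem:index}(iii) give $p_{n,i}\geq e^{-o(n)}$. This single Betti number provides the lower bound. For the upper bound, Poincar\'e duality gives $\sum_jb_j(Z)\leq2+2\sum_{j\leq i}\tb_j(Z)$. By \eqref{eqn:MV} and Theorem \ref{thm:general}, the mean of this is at most $2+4K_n\E|\det(W-s)|$. Lemma \ref{lem:common}(iii) and \eqref{eqn:savg} bound it by $(d-1)^{n/2}e^{o(n)}$. \qed

\subsection{Threshold for homology.}
We prove Theorem \ref{thm:threshold}. By \eqref{eqn:kostlan}, $\E[\tb_i(Z)]\leq(Cd/d_{n,i})^{n/2}$, and (a) follows from Markov's inequality.

For (b), we look for folds at many distant points. We may assume $d\geq n^{10}$. Let $x_1,\dots,x_L$ be a maximal family in $S^n$ with
\[
d\,(1-\langle x_j,x_k\rangle^2)\geq n^{10}\qquad(j\neq k).
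\]
For uniform $x$, the variable $1-\langle x,x_j\rangle^2$ has the law $\mathrm{Beta}(\frac n2,\frac12)$, so it is below $a$ with probability at most $a^{n/2}$. Maximality then gives $L\geq(d/n^{10})^{n/2}$. The balls $B(x_j,6\ell)$ are disjoint.

Let $\mc Q_j$ be the event that $\mc E_i(0)$, $|g|<\ell^3$ and (F3) hold at $x_j$, and let $q$ be its probability. By \eqref{eqn:probE}, Lemma \ref{lem:jets}, and $\P(|g|<\ell^3)\geq n^{-Cn}$,
\begin{equation}\label{eqn:q}
q\geq n^{-C_1n}p_{n,i}\geq e^{-6n^2},\qquad\P(\mc Q_j\text{ holds and $x_j$ is not a fold})\leq Ce^{-cn^4}q.
\end{equation}

We next check that these events are almost pairwise independent. The event $\mc Q_j$ is determined by the independent standard Gaussian variables
\[
\zeta_{\mathbf a}(x_j)=\Big(\frac{\mathbf a!\,d!}{(d-|\mathbf a|)!}\Big)^{-1/2}\partial^{\mathbf a}P_d(x_j),\qquad|\mathbf a|\leq3,
\]
where the derivatives are taken along an orthonormal basis of $x_j^\perp$. For $j\neq k$ put $t=\langle x_j,x_k\rangle$ and $\Theta=d(1-t^2)\geq n^{10}$. Differentiate the covariance $\langle x,x'\rangle^d$, and use that a unit vector orthogonal to one of the two points has inner product at most $\sqrt{1-t^2}$ with the other. This gives
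\[
|\E[\zeta_{\mathbf a}(x_j)\zeta_{\mathbf b}(x_k)]|\leq C(1+\Theta)^3|t|^{d-6}\leq C(1+\Theta)^3e^{-\Theta/4}\leq e^{-n^9}.
\]
There are at most $(n+1)^3$ variables at each point. By Pinsker's inequality, the joint law of the two families is within $e^{-n^8}$ of the product law in total variation.

Consequently $Y=\sum_j\1_{\mc Q_j}$ satisfies
\[
\frac{\operatorname{Var}Y}{(\E Y)^2}\leq\frac1{Lq}+e^{12n^2-n^8},\qquad\E Y=Lq\geq\Big(\frac d{n^{10+2C_1}d_{n,i}}\Big)^{n/2}.
\]
Take $C\geq11+2C_1$ in the statement, so that $Lq\geq n^{n/2}(d/(n^Cd_{n,i}))^{n/2}\to\infty$. By Chebyshev's inequality, and by Markov's inequality with the second bound in \eqref{eqn:q}, at least $Lq/2$ of the points $x_j$ are folds with probability tending to one. Lemma \ref{lem:link} and \eqref{eqn:MV} prove (b).

For the last assertion, \eqref{eqn:DM} gives $d_{n,0}=3^{n/2+o(n)}$. Also, the values of $P_d$ at the $n+1$ coordinate vectors are independent and symmetric, so $\P(Z=\emptyset)\leq2^{-n}$. \qed

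\subsection{Mixed spherical spin glasses.}
We prove Theorem \ref{thm:spin}. Under (M), the pair $(f_0/\sqrt n,s)$ has density proportional to $ne^{-nQ}$, with a constant depending only on $\xi$. By \eqref{eqn:parameters},
\begin{equation}\label{eqn:Sigma}
\Sigma(u,\alpha)=\lim_{n\to\infty}\frac1n\log K_n+\Omega(y_\alpha)-Q(u,y_\alpha).
\end{equation}
Fix a small $\epsilon>0$ such that $I=(y_\alpha-\epsilon,y_\alpha+\epsilon)\subset(-2,2)$.

\medskip
\noindent\emph{Upper bound.} If $\delta$ is small in terms of $\epsilon$ and $\alpha$, and $n$ is large, then on $\mc R$ the condition $\ind(W-s)\in\{i,i+1\}$ forces $s\in I$. Apply Lemma \ref{lem:common}(iii) and the Laplace method to the two upper bounds in Theorem \ref{thm:general}, then let $\delta\downarrow0$ and $\epsilon\downarrow0$. We obtain
\[
\limsup_{n\to\infty}\frac1n\log\E[b_i(\{f\leq u\sqrt n\})]\leq\min\Big\{\sup_{u'\leq u}\Sigma(u',\alpha),\ \sup_{u'\geq u}\Sigma(u',\alpha)\Big\}.
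\]
The function $\Sigma(\cdot,\alpha)$ is concave, so this minimum equals $\Sigma(u,\alpha)$.

\medskip
\noindent\emph{Lower bound.} By the semicircle law, $\P(\lambda_{i+1}\in I)\to1$. For any fixed $\delta$, Proposition \ref{prop:lower} provides an event $\mc B$ of probability at least $1/3$. Given $W\in\mc B$, the event $\mc E_i(u\sqrt n)$ holds whenever
\[
f_0-u\sqrt n\in\Big(-\frac{2\ell^3}3,-\frac{\ell^3}3\Big)\qquad\text{and}\qquad s\in\Big(\lambda_{i+1}-\frac{8\ell}\sigma,\ \lambda_{i+1}-\frac{6\ell}\sigma\Big).
\]
This rectangle has area at least $n^{-C}$. Its probability is therefore at least $n^{-C}e^{-nQ(u,y_\alpha)-C\epsilon n}$, where $C$ may now depend on $u$. On the rectangle, Proposition \ref{prop:lower} gives
\[
|\det(W-s)|\geq n^{-C}e^{n\Omega(y_\alpha)-C(\epsilon+\delta^{1/3})n}.
\]
Insert these estimates in Theorem \ref{thm:general}, use \eqref{eqn:Sigma}, and let $\delta,\epsilon\downarrow0$. \qed

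\end{document}
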